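\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}

\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\K}{\mathbb K}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\cM}{\mathcal M}
\newcommand{\cC}{\mathcal C}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\FS}{\mathrm{FS}}
\newcommand{\pt}{\mathrm{pt}}
\DeclareMathOperator{\GW}{GW}
\DeclareMathOperator{\coker}{coker}

\title[Filling rigidity beyond the Fano range]{Lines on hypersurfaces and filling rigidity\\ beyond the Fano range}
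\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that a closed integral symplectic $2n$-manifold is homotopy equivalent to $\CP^n$, with the same Chern classes, if it contains a smooth projective hypersurface of degree $k\le 2n-3$ as a divisor dual to $k[\omega]$. This is the whole range in which every hypersurface contains a line. It includes the quintic threefold and hypersurfaces of general type, and a singular version applies in arbitrarily large degree. We deduce homological uniqueness of $H_1$-injective Liouville fillings for the ideal boundaries of the corresponding affine varieties. We also determine the Stein fillings up to homotopy equivalence for smooth hypersurfaces, and up to diffeomorphism for fiber-type hyperplane arrangements. The proofs localize an Euler class on the moduli space of lines.
\end{abstract}

\maketitle

\section{Introduction}\label{s:intro}

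An ample divisor often determines the projective manifold that contains it. For instance, suppose a smooth hypersurface $\Delta\subset\CP^n$ of degree $k$, with $n\ge3$, is an ample divisor in a projective manifold $X$, with normal bundle $\cO(k)$. The Lefschetz theorem and the theorem of Kobayashi and Ochiai \cite{KO} then give $X=\CP^n$. The symplectic version of this problem asks for the fillings of the boundary of a neighborhood of $\Delta$. In degree one it is answered by the Eliashberg--Floer--McDuff theorem \cite{McD}.

Zhou \cite{Zhou} recently proved a recognition theorem for $\CP^n$ from Gromov--Witten invariants. He used it to obtain homological uniqueness of fillings for complements of hypersurfaces having a component of degree $k<n$. That argument counts lines of $\Delta$ through a general point of $\Delta$, and no such lines exist outside the Fano range $k\le n$. In this paper we show that the lines need not cover $\Delta$. Finitely many of them are enough.

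\subsection{A recognition criterion}
We normalize $\omega_{\FS}$ so that projective lines have area one. A symplectic form is \emph{integral} if its periods are integers.

\begin{definition}
Let $\Delta=\{F=0\}\subset\CP^n$ be a reduced hypersurface of degree $k$. We say that $\Delta$ satisfies \emph{condition} (L) if there are an irreducible subvariety $Z\subset\Delta$ and an integer $m\ge1$ such that $F$ vanishes to order at least $m$ at every point of $Z$, and
\begin{equation}\label{eqn:L}
k\le n-3+\dim_\C Z+m. \tag{L}
\end{equation}
\end{definition}

Every reduced hypersurface of degree $k\le 2n-3$ satisfies (L): take $m=1$ and let $Z$ be a component. So does a hypersurface of any degree with a point of multiplicity at least $k-n+3$.

\begin{thmx}\label{thm:A}
Let $(X,\omega)$ be a closed connected integral symplectic manifold of dimension $2n\ge4$, and let $\Delta\subset\CP^n$ be a hypersurface of degree $k$ satisfying \emph{(L)}. Suppose that a neighborhood of $\Delta$ embeds symplectically in $X$, so that $[\Delta]$ is Poincar\'e dual to $k[\omega]$. Then:
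\begin{enumerate}[label=(A\arabic*)]
\item $X$ is homotopy equivalent to $\CP^n$, and $h=[\omega]$ generates $H^2(X;\Z)$.
\item The total Chern class of $X$ is $(1+h)^{n+1}$.
\item The class $B\in H_2(X;\Z)$ of area one has $\GW_{X,B}(\pt,\pt)=1$.
\end{enumerate}
\end{thmx}

If $\Delta$ is smooth, it suffices that $X$ contain a symplectic submanifold symplectomorphic to $(\Delta,\omega_{\FS})$ and dual to $k[\omega]$. Indeed, $H^2(\Delta;\Z)$ is torsion free, so the normal bundle is $\cO(k)$ and the symplectic neighborhood theorem applies. The range $k\le2n-3$ contains the Calabi--Yau degree when $n\ge4$, and degrees of general type when $n\ge5$. For example, an integral symplectic $8$-manifold containing a quintic threefold dual to $5[\omega]$ is a homotopy $\CP^4$. The reason is that the quintic has $2875$ lines; see Example~\ref{ex:quintic}.

To prove Theorem~\ref{thm:A}, we choose an almost complex structure that is standard near $\Delta$. The polynomial $F$ then defines a section of a vector bundle over a moduli space of lines in $X$. This section vanishes only at lines inside $\Delta$, so certain integrals of its Euler class are the same for $X$ and for $\CP^n$. On the other hand, the relation $[\omega]^{n+1}=0$ makes each of these integrals a universal multiple of the number of lines through two points.

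Counting lines on a hypersurface by an Euler class is classical. For algebraic varieties it underlies the quantum Lefschetz principle of Kontsevich \cite{Kon} and the tangency formulas of Gathmann \cite{Gat}. In the symplectic category, Zhou \cite[\S5]{Zhou}, using his work with Cieliebak, and Li and Pusey-Nazzaro \cite{LP} compare curves in a divisor with ambient curves by imposing tangency at fixed points of the divisor. Dispensing with the point constraint is what allows us to leave the Fano range.

\subsection{Consequences for symplectic fillings}
For a reduced hypersurface $D\subset\CP^n$, let $A_D$ be the Stein domain obtained by removing a small neighborhood of $D$, and let $Y_D$ be its contact boundary. See \S\ref{s:filling} for the precise definition.

\begin{thmx}\label{thm:B}
Let $n\ge3$, and suppose that some union of components of $D$ satisfies \emph{(L)}. This holds, for example, if $D$ has a component of degree at most $2n-3$. Let $W$ be a Liouville filling of $Y_D$ for which $H_1(Y_D;\Z)\to H_1(W;\Z)$ is injective. Then:
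\begin{enumerate}[label=(B\arabic*)]
\item\label{B1} $\pi_1(Y_D)\to\pi_1(W)$ is surjective.
\item\label{B2} $H_q(W;\Z)\cong H_q(A_D;\Z)$ for all $q$.
\item\label{B3} $H_q(Y_D;\Z)\to H_q(W;\Z)$ is onto for all $q$, and bijective for $q\le n-2$.
\item\label{B4} $c(W)=(1+h)^{n+1}$ for a torsion class $h\in H^2(W;\Z)$.
\end{enumerate}
\end{thmx}

When $D$ has a component of degree less than $n$, parts \ref{B2}--\ref{B4} are due to Zhou \cite[Theorem D]{Zhou}. That theorem also shows that the image of $\pi_1(Y_D)$ normally generates $\pi_1(W)$, so \ref{B1} strengthens it even in that range. The second filling of $L(4,1)$, the boundary of the complement of a conic, is cited in \cite{Zhou} as a reason for requiring $k<n$. That filling is simply connected, so the hypothesis on $H_1$ already excludes it.

Weinstein fillings, and in particular Stein fillings, always satisfy the hypothesis on $H_1$. For them we can go beyond homology.

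\begin{thmx}\label{thm:C}
Let $D$ be as in Theorem~\ref{thm:B}, and let $W$ be a Weinstein filling of $Y_D$.
\begin{enumerate}[label=(C\arabic*)]
\item\label{C1} If $D$ is smooth, of degree $k\le2n-3$, then $W$ is homotopy equivalent to $A_D$.
\item\label{C2} If $A_D$ is aspherical, then the identity of $Y_D$ extends to a homotopy equivalence $W\to A_D$.
\item\label{C3} Suppose that $A_D$ is aspherical and that $\pi_1(A_D)$ satisfies the $K$- and $L$-theoretic Farrell--Jones conjectures. Then the identity of $Y_D$ extends to a homeomorphism $W\to A_D$. If in addition the degrees of the components of $D$ have greatest common divisor one, then $W$ is diffeomorphic to $A_D$.
\end{enumerate}
\end{thmx}

The complement of a fiber-type hyperplane arrangement in $\C^n$ is an iterated bundle of punctured lines, and so is the moduli space $M_{0,n+3}\subset\CP^n$. These varieties are aspherical, and their fundamental groups are normally poly-free. Br\"uck, Kielak and Wu \cite{BKW} proved the Farrell--Jones conjectures for such groups. Hence, for $n\ge3$, the ideal boundary of each of them has exactly one Stein filling up to diffeomorphism. For $(\C^*)^n$ this is known for all Liouville fillings, by Bowden--Gironella--Moreno \cite{BGM} and Geiges--Kwon--Zehmisch \cite{GKZ}. For general arrangements, the cohomology ring of a filling was found in \cite[Theorem E]{Zhou}.

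We do not decide whether a line through two points forces $X$ to be homeomorphic to $\CP^n$, which is asked in \cite{Zhou}. Nor do we determine the diffeomorphism type in \ref{C1}. For smooth hypersurfaces the bound $2n-3$ is the limit of the method, since a general hypersurface of larger degree contains no line. We do not know whether the conclusions fail there.

\subsection*{Organization of the paper}
In \S\ref{s:lines} we study the universal family of lines and reduce recognition to a single intersection number. We compute this number and prove Theorem~\ref{thm:A} in \S\ref{s:euler}. Theorems~\ref{thm:B} and~\ref{thm:C} are proved in \S\ref{s:filling}. Only classical transversality for simple spheres is needed, and the proofs do not depend on the results of \cite{Zhou}.

\section{The universal family of lines}\label{s:lines}

In this section $(X^{2n},\omega)$ is a connected integral symplectic manifold without boundary. We allow $X$ to be non-compact, which is needed for \ref{B1}. Cohomology has real coefficients unless others are indicated.

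\subsection{Lines}
Fix a compatible almost complex structure $J$. A \emph{line} is a $J$-holomorphic sphere of area one. Lines are simple, because every non-constant sphere has positive integer area. Let $\cM$ be the space of lines with Chern number $n+1$, modulo reparametrization. We call $J$ \emph{admissible} if $\cM$ is compact and its elements are Fredholm regular. In that case $\cM$ is a closed oriented manifold of dimension $4n-4$, possibly disconnected. Adding a marked point gives a $\CP^1$-bundle and an evaluation map
\[
\pi:\cC\to\cM,\qquad \ev:\cC\to X.
\]

\begin{lemma}\label{lem:generic}
Let $X$ be closed. Let $N\subset X$ be a compact submanifold of codimension zero, a neighborhood of which is identified symplectically with an open subset of $\CP^n$. Let $\nu$ be a smooth map from a closed manifold to $X$. Then there is an admissible $J$, standard on $N$, for which $\ev$ is transverse to $\nu$.
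\end{lemma}

\begin{proof}
A stable map of area one has only one non-constant component. So $\cM$ is compact for every $J$, by Gromov compactness.

A line contained in $N$ is a projective line, and its linearized operator is the Dolbeault operator of $\cO(2)\oplus\cO(1)^{n-1}$. It is therefore regular, and $\ev$ is a submersion at each of its points.

Any other line has an open set of injective points mapped into $X\setminus N$. For such lines, variations of $J$ supported in $X\setminus N$ make the universal moduli space smooth and its evaluation map a submersion; see \cite[\S\S3.2 and 3.4]{MS} and \cite[Chapter 4]{Wen}. Indeed, restrict the universal linearized operator to vector fields vanishing at the marked point. An element of its cokernel vanishes near those injective points, and hence everywhere by unique continuation. The Sard--Smale theorem now provides $J$.
\end{proof}

\subsection{Tautological classes}
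Let $J$ be admissible, and let $\psi\in H^2(\cC)$ be the first Chern class of the vertical cotangent bundle of $\pi$. We define
\[
x=\ev^*[\omega],\qquad y=x+\psi,\qquad \delta(X)=\int_{\cC}x^ny^{n-1}.
\]
If $X$ is non-compact, then $[\omega]^n=0$ and so $\delta(X)=0$.

\begin{lemma}\label{lem:relations}
For $j\ge0$ we have $\pi^*\pi_*(x^{j+1})=\sum_{i=0}^jx^iy^{j-i}$. Consequently,
\begin{equation}\label{eqn:relations}
\sum_{i=0}^nx^iy^{n-i}=0,\qquad y^{n+1}=0.
\end{equation}
\end{lemma}

\begin{proof}
The classes $x$ and $\psi$ have degrees $1$ and $-2$ on the fibers. Thus $x+y$ has degree zero on the fibers, and it is pulled back from $\cM$ by the Leray--Hirsch theorem. Write $\cC$ as the sphere bundle of an oriented real vector bundle $V$ of rank three. Then $\psi^2=\pi^*p_1(V)$, so $4xy=(x+y)^2-\psi^2$ is also pulled back from $\cM$.

The formula follows by induction from $\pi_*1=0$, $\pi_*x=1$ and
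\[
x^{j+1}=(x+y)\,x^j-(xy)\,x^{j-1}.
\]
Since $x^{n+1}=0$, the case $j=n$ gives the first relation. Multiplying it by $x-y$ gives the second.
\end{proof}

\begin{lemma}\label{lem:integral}
Let $0\le z\le n-1$, and let $\zeta\in H^{2n-2z}(X)$ satisfy $\zeta\,[\omega]^z=d\,[\omega]^n$ with $d\in\R$. Then every polynomial $P=\sum_i p_i\,x^iy^{n-1+z-i}$ satisfies
\[
\int_{\cC}\ev^*\zeta\cdot P=d\,(p_z-p_{z-1})\,\delta(X),
\]
where $p_{-1}=0$.
\end{lemma}

\begin{proof}
The terms with $i>z$ vanish because $\zeta[\omega]^i=0$. Those with $i<z-1$ vanish because $y^{n+1}=0$. The monomial with $i=z$ contributes $d\,\delta(X)$. For $z\ge1$, multiplying the first relation in \eqref{eqn:relations} by $\ev^*\zeta\cdot x^{z-1}$ gives
\[
\ev^*\zeta\cdot x^{z-1}y^n=-\ev^*\zeta\cdot x^zy^{n-1}.\qedhere
\]
\end{proof}

\subsection{Reading off the topology}
The homotopy equivalence in the next proposition is a case of \cite[Theorem A]{Zhou}. We include a short direct proof. It sweeps $X$ by the lines through a point, in the manner of McDuff \cite{McD} and Pieloch \cite{Pie}. A related rational argument is indicated in a remark in \cite[\S3]{Zhou}.

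\begin{proposition}\label{prop:sweep}
Suppose that $X$ is closed and $\int_X\omega^n=1$. Then $\delta(X)$ is the sum of $\GW_{X,B}(\pt,\pt)$ over the classes $B$ of area one. If $\delta(X)=1$, then $X$ is homotopy equivalent to $\CP^n$ and $[\omega]$ generates $H^2(X;\Z)$.
\end{proposition}

\begin{proof}
Let $p$ be a regular value of $\ev$. The submanifold $\cM_p=\ev^{-1}(p)\subset\cC$ is Poincar\'e dual to $x^n$. Let $\cC_p\to\cM_p$ be the pullback of $\cC$ along $\pi:\cM_p\to\cM$. It has an evaluation map $e:\cC_p\to X$ and a tautological section $\sigma$, and $e\circ\sigma$ is constant. The degree of $e$ is the signed number of lines through $p$ and a second generic point, which is the sum in the statement. By Lemma~\ref{lem:relations},
\[
\deg e=\int_{\cC_p}e^*\omega^n=\int_{\cM_p}\pi^*\pi_*(x^n)
=\int_{\cC}x^n\sum_{i=0}^{n-1}x^iy^{n-1-i}=\delta(X).
\]

Now assume $\deg e=1$. The fundamental group of each component of $\cC_p$ is carried by $\sigma$, so $e$ lifts to the universal cover of $X$. As $e$ has degree one, $X$ is simply connected. In particular $[\omega]$ has a unique integral lift $h$.

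Let $\K$ be a field. The class $\xi=e^*h$ has degree one on the fibers, and $\sigma^*\xi=0$. By Leray--Hirsch, every class in $H^*(\cC_p;\K)$ killed by $\sigma^*$ is a multiple of $\xi$. Suppose that $\gamma\in H^i(X;\K)$ satisfies $h\gamma=0$, where $i<2n$. For each $\beta\in H^{2n-i}(X;\K)$ we have $\sigma^*e^*\beta=0$, so $e^*\beta=b\,\xi$ for some $b$. Then
\[
\langle\beta\gamma,[X]\rangle=\langle b\cdot e^*(h\gamma),[\cC_p]\rangle=0,
\]
and $\gamma=0$ by Poincar\'e duality.

Thus multiplication by $h$ is injective on $H^i(X;\K)$ for $i<2n$. Each odd group then injects into $H^{2n+1}=0$, each even group injects into $H^{2n}=\K$, and $h^n\ne0$. Hence $H^*(X;\K)=\K[h]/(h^{n+1})$. The class $h$ is represented by a map $X\to\CP^n$, which induces an isomorphism on cohomology over every field. It is a homotopy equivalence by Whitehead's theorem.
\end{proof}

\section{Proof of Theorem \ref{thm:A}}\label{s:euler}

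Fix $\Delta=\{F=0\}$, $Z$ and $m$ as in condition (L), and a resolution of singularities $\nu:\widetilde Z\to Z$. We write
\[
z=\dim_\C Z,\qquad r=k-m+1,\qquad s=n-1+z-r.
\]
Then $r\ge1$ because $m\le k$, and \eqref{eqn:L} says that $s\ge1$. Define integers $q_i$ by
\begin{equation}\label{eqn:Q}
Q(x,y)=\prod_{j=m}^k\big((k-j)x+jy\big)=\sum_iq_i\,x^iy^{r-i}.
\end{equation}
We have $q_i>0$ for $0\le i\le r-1$, and $q_i=0$ for all other $i\in\Z$.

\begin{lemma}\label{lem:Newton}
There is an integer $a$ with $0\le a\le s$ and $q_{z-a}\ne q_{z-a-1}$.
\end{lemma}

\begin{proof}
Otherwise $q_i$ is constant on the interval $r-n=z-s-1\le i\le z$. This interval has $s+2\ge3$ elements. It contains $\min(z,r-1)$, so the constant is positive. But $Q(t,1)$ has only real roots, so Newton's inequalities give $q_i^2>q_{i-1}q_{i+1}$ for any three consecutive positive coefficients. This is a contradiction.
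\end{proof}

\subsection{An Euler class supported on the lines of $\Delta$}

\begin{proposition}\label{prop:euler}
Let $(X,\omega)$ be as in \S\ref{s:lines}. Suppose that $X$ contains a symplectic copy of an open neighborhood $U$ of $\Delta\subset\CP^n$, and that
\begin{equation}\label{eqn:dual}
\Delta\cdot B=k\,\omega(B)\qquad\text{for all }B\in H_2(X;\Z).
\end{equation}
Let $J$ be admissible and standard on $U$, with $\ev$ transverse to $\nu$. Then $\delta(X)=1$. In particular $X$ is closed, and $\int_X\omega^n=1$.
\end{proposition}

\begin{proof}
\emph{Step 1: the bundle and its section.}
Glue $\cO(k)|_U$ to the trivial line bundle on $X\setminus\Delta$ using the trivialization $F$. This gives a complex line bundle $\cL\to X$ with a section, again called $F$, whose zero set is $\Delta$. By \eqref{eqn:dual}, $c_1(\cL)=k[\omega]$. The transition functions of $\cL$ are holomorphic functions on open subsets of $U$, where $J$ is standard. Therefore, for every line $u$, the bundle $u^*\cL$ is holomorphic of degree $k$, and $u^*F$ is a holomorphic section.

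Let $E\to\cC$ be the complex vector bundle of rank $r$ whose fiber at a marked line $(u,w)$ is
\[
E_{(u,w)}=\{f\in H^0(\CP^1,u^*\cL): \operatorname{ord}_wf\ge m\}.
\]
These spaces form a vector bundle because the corresponding $H^1$ vanishes. The order of vanishing at $w$ filters $E$, with graded pieces $\cL_{u(w)}\otimes(T_w^*\CP^1)^{\otimes j}$ for $m\le j\le k$. Hence
\[
c_r(E)=\prod_{j=m}^k(kx+j\psi)=Q(x,y).
\]

By transversality, the fiber product $T=\cC\times_X\widetilde Z$ is a closed oriented manifold of dimension $2(n-1+z)=2(r+s)$. We pull $E$, $x$ and $y$ back to $T$. If $u(w)\in Z$, then $u^*F$ vanishes at $w$ to order at least $m$. So $u\mapsto u^*F$ is a section $\phi$ of $E$ over $T$. It vanishes exactly where the line $u$ lies in $\Delta$. With $a$ as in Lemma~\ref{lem:Newton}, set
\[
I(X)=\int_Tc_r(E)\,x^ay^{s-a}.
\]

\emph{Step 2: $I(X)$ does not depend on $X$.}
Let $T_U\subset T$ be the open set where $u(\CP^1)\subset U$. It contains the compact set $\phi^{-1}(0)$. The section $\phi$ lifts $c_r(E)$ to a relative Euler class in
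\[
H^{2r}\big(T,T\setminus\phi^{-1}(0)\big)=H^{2r}\big(T_U,T_U\setminus\phi^{-1}(0)\big).
\]
Thus $I(X)$ is determined by the oriented manifold $T_U$ and the restrictions of $E$, $\phi$, $x$ and $y$ to it.

The lines of $X$ lying in $U$ are precisely the projective lines in $U$. They have Chern number $n+1$, and their moduli space carries its complex orientation. So all these data are the same for $X$ and for $\CP^n$ with its standard complex structure, which is admissible and has submersive evaluation map. We conclude that $I(X)=I(\CP^n)$.

\emph{Step 3: $I(X)$ is a fixed non-zero multiple of $\delta(X)$.}
Let $\zeta\in H^{2n-2z}(X)$ be the class dual to $[Z]$. The image of $[T]$ in $\cC$ is Poincar\'e dual to $\ev^*\zeta$. If $X$ is closed, then \eqref{eqn:dual} gives $\int_X\omega^n=\frac1k\int_\Delta\omega^{n-1}=1$, and hence
\[
\zeta\,[\omega]^z=(\deg Z)\,[\omega]^n.
\]
If $X$ is non-compact, both sides of this equation vanish. In either case, Lemma~\ref{lem:integral} applied to $P=x^ay^{s-a}Q$ yields
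\begin{equation}\label{eqn:I}
I(X)=(\deg Z)\,(q_{z-a}-q_{z-a-1})\,\delta(X).
\end{equation}
The same formula holds for $\CP^n$, and its coefficient is non-zero. By Step 2, $\delta(X)=\delta(\CP^n)$. Finally, $\delta(\CP^n)=1$ by Proposition~\ref{prop:sweep}.
\end{proof}

\begin{example}\label{ex:quintic}
Let $\Delta\subset\CP^4$ be a smooth quintic, with $Z=\Delta$ and $m=1$. Then $z=3$, $r=5$, $s=1$ and
\[
Q=5y\,(24x^4+154x^3y+269x^2y^2+154xy^3+24y^4).
\]
For $a=1$, the number $I(X)$ counts the lines on $\Delta$. Formula \eqref{eqn:I} becomes
\[
2875=5\cdot5\cdot(269-154)\cdot\delta(X).
\]
So the lines on the quintic force a line through two general points of $X$.
\end{example}

\subsection{Recognition}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
By Lemma~\ref{lem:generic} we can choose $J$ as in Proposition~\ref{prop:euler}, after shrinking the neighborhood $U$ of $\Delta$. Then $\delta(X)=1$ and $\int_X\omega^n=1$, and Proposition~\ref{prop:sweep} gives (A1) and (A3).

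For $j<n$, the restriction $H^{2j}(X)\to H^{2j}(U)$ is injective, because $\int_\Delta\omega^{n-1}\neq0$. Since $TX|_U=T\CP^n|_U$, this gives $c_j(X)=\binom{n+1}{j}h^j$. The top Chern class is $\chi(X)h^n=(n+1)h^n$. This proves (A2).
\end{proof}

\section{Applications to symplectic fillings}\label{s:filling}

Let $n\ge3$, and let $G$ be a reduced homogeneous polynomial defining $D$. The function
\[
\rho([v])=-\log\frac{|G(v)|^2}{|v|^{2\deg G}}
\]
is a strictly plurisubharmonic exhaustion of $\CP^n\setminus D$. It determines a Liouville form $\lambda$, which we scale so that $d\lambda=\omega_{\FS}$. Since $e^{-\rho}$ is real algebraic, $\rho$ has finitely many critical values. Fix $c$ larger than all of them, and put
\[
A=A_D=\{\rho\le c\},\qquad Y=Y_D=\partial A,\qquad N=\CP^n\setminus\operatorname{int}A.
\]

Let $W$ be a Liouville filling of $Y$. We rescale its Liouville form and attach a piece of the symplectization, so that a collar of $Y$ in $W$ is identified with a collar of $Y$ in $(A,\lambda)$. As in \cite{Zhou}, we form the closed symplectic manifold
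\[
X=N\cup_YW.
\]

\subsection{Liouville fillings}
To obtain \ref{B1} we work in a covering of $W$ and cap off only one boundary component. The use of the remaining convex boundary components as barriers goes back to \cite{McD}; see \cite{BGZ} for covering arguments of this kind.

\begin{proof}[Proof of Theorem~\ref{thm:B}]
Let $\Delta\subset D$ satisfy (L). By Lemma~\ref{lem:generic}, choose an admissible $J$ on $X$ that is standard on $N$ and on a collar of $Y$ in $W$, with $\ev$ transverse to $\nu$.

Let $\widehat W\to W$ be the connected covering corresponding to the image of $\pi_1(Y)$. Then $Y$ lifts to a boundary component of $\widehat W$. Glue $N$ to that component to obtain $\widehat X=N\cup_Y\widehat W$, and let $X'$ be the interior of $\widehat X$. Pull back $\omega$ and $J$ by the natural map $\tau:\widehat X\to X$. We check that Proposition~\ref{prop:euler} applies to $X'$.

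The map $H_1(Y;\Z)\to H_1(\widehat W;\Z)$ is injective, since its composition with the map to $H_1(W;\Z)$ is. By Mayer--Vietoris, $H_2(\widehat X;\Z)$ is generated by classes from $N$ and from $\widehat W$. On classes from $\widehat W$, both $\omega$ and the intersection number with $\Delta$ vanish. On classes from $N$, both can be computed in $\CP^n$. Hence $\omega$ is integral on $X'$ and \eqref{eqn:dual} holds. The same argument with $W$ in place of $\widehat W$ shows that $\omega$ is integral on $X$, as was needed to choose $J$.

Lines in $X'$ project to lines in $X$, and $\tau$ is a local diffeomorphism on $X'$. So regularity and transversality are inherited from $X$.

For compactness, take a sequence of lines $u_j$ in $X'$. After reparametrizing and passing to a subsequence, $\tau\circ u_j$ converges smoothly. Each $u_j$ meets the compact set $N$, because $\omega$ is exact on $\widehat W$. Closed bounded sets of $\widehat X$ are compact for the pulled-back metric. Hence a further subsequence converges to a $J$-holomorphic sphere $u:\CP^1\to\widehat X$ meeting $N$. Near $\partial\widehat X$, the plurisubharmonic function $\rho\circ\tau$ is at most $c$, with equality exactly on $\partial\widehat X$. By the strong maximum principle, $u^{-1}(\partial\widehat X)$ is open and closed. It is not all of $\CP^1$, so it is empty. Thus $u$ is a line in $X'$, and $J$ is admissible on $X'$.

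Proposition~\ref{prop:euler} now shows that $X'$ is closed. So $\widehat W$ has no boundary component other than $Y$, and the covering has degree one. This proves \ref{B1}. It also shows that $X'=X$, so $X$ satisfies the conclusions of Theorem~\ref{thm:A}. Restricting (A2) to $W$, where $\omega$ is exact, gives \ref{B4}.

We use integer coefficients for the rest of the proof. Since $A$ is Stein, $\CP^n$ is obtained from $N$ by attaching cells of dimension at least $n\ge3$. So $N$ is simply connected and $H^2(N)$ is torsion free. Therefore $h|_N$ is the restriction of the hyperplane class of $\CP^n$. The maps $H^j(X)\to H^j(N)$ and $H^j(\CP^n)\to H^j(N)$ thus have the same image, and both are injective for $j<2n$. For $q\ge1$, duality and excision give
\[
H_q(W)\cong H^{2n-q}(X,N)\cong\coker\big(H^{2n-q-1}(X)\to H^{2n-q-1}(N)\big).
\]
The same computation for $\CP^n$ identifies this group with $H_q(A)$, which proves \ref{B2}. This last step follows \cite[\S5]{Zhou}.

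For $q\ge1$, the map $H_q(W)\to H_q(X)$ is zero. Indeed, $H_q(X)$ is detected by powers of $\omega$, which is exact on $W$. Hence $H_q(W)\to H_q(W,Y)=H_q(X,N)$ is zero, and $H_q(Y)\to H_q(W)$ is onto. For $q\le n-2$ we have $H_q(Y)\cong H_q(A)\cong H_q(W)$. A surjection between isomorphic finitely generated abelian groups is bijective, so \ref{B3} follows.
\end{proof}

From now on $W$ is a Weinstein filling. It has the homotopy type of a finite $n$-dimensional complex, and it is obtained from $Y$ by attaching cells of dimension at least $n$. In particular $\pi_1(Y)\to\pi_1(W)$ is an isomorphism, and Theorem~\ref{thm:B} applies. By \ref{B2},
\begin{equation}\label{eqn:chi}
\chi(W)=\chi(A).
\end{equation}

\subsection{Smooth hypersurfaces}
We need the following classification.

\begin{theorem}[Dyer \cite{Dyer}]\label{thm:Dyer}
Consider finite connected $n$-dimensional complexes with fundamental group $\Z/k$ and $(n-1)$-connected universal cover. Two of them with the same Euler characteristic $\chi$ are homotopy equivalent, unless $n$ is odd and $\chi=0$. In that case each is homotopy equivalent to a lens space.
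\end{theorem}

\begin{proof}[Proof of \ref{C1} of Theorem~\ref{thm:C}]
All homology groups in this proof have integer coefficients. Let $S\to X$ be the circle bundle with Euler class $h$. By Theorem~\ref{thm:A}, $S$ is a homotopy $(2n+1)$-sphere. The submanifold $K=S|_D$ is diffeomorphic to the link of the affine cone over $D$. It has dimension $2n-1$ and is $(n-2)$-connected \cite[Theorem 5.2]{Mil}. Since $N$ is a tubular neighborhood of $D$, we have $S|_W\simeq S\setminus K$. Alexander duality and Poincar\'e duality give
\begin{equation}\label{eqn:Alexander}
H_{n-1}(S|_W)\cong H^{n+1}(K)\cong H_{n-2}(K)=0.
\end{equation}

By the Lefschetz theorem, $D$ is simply connected and $h|_D$ is primitive. The circle bundle $Y\to D$ has Euler class $\pm kh$. Hence $\pi_1(Y)=\Z/k$, and $h|_Y$ has order $k$. The universal cover of $Y$ is $K$. Its deck transformations are rotations of the fibers, so they are isotopic to the identity.

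The universal cover $\widetilde W$ is obtained from $K$ by attaching cells of dimension at least $n$. So it is $(n-2)$-connected, and $H_{n-1}(K)\to H_{n-1}(\widetilde W)$ is onto. In particular, the deck group acts trivially on $H_{n-1}(\widetilde W)$.

The class $h|_W$ is torsion, and its restriction to $Y$ has order $k$. Therefore $S|_W$ is the flat circle bundle of a faithful character of $\pi_1(W)=\Z/k$. In other words, it is the mapping torus of a generator $t$ of the deck group of $\widetilde W$. In the Wang sequence
\[
H_{n-1}(\widetilde W)\xrightarrow{\ t-1\ }H_{n-1}(\widetilde W)\longrightarrow H_{n-1}(S|_W),
\]
the first map is zero, and the last group vanishes by \eqref{eqn:Alexander}. So $\widetilde W$ is $(n-1)$-connected.

The same holds for $A$. Its universal cover is the Milnor fiber of the cone over $D$, so $k\chi(A)=1+(-1)^n(k-1)^{n+1}$. This vanishes only if $n$ is odd and $k=2$, and then the only lens space is $\mathbb{RP}^n$. By \eqref{eqn:chi} and Theorem~\ref{thm:Dyer}, $W$ is homotopy equivalent to $A$.
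\end{proof}

\subsection{Aspherical complements}

\begin{proof}[Proof of \ref{C2} of Theorem~\ref{thm:C}]
Let $\Gamma=\pi_1(Y)=\pi_1(W)=\pi_1(A)$. Since $A$ is a $K(\Gamma,1)$, the inclusion $Y\to A$ extends to a map $f:W\to A$. It is a degree one map of pairs, and it is the identity on the boundary.

Let $K_j$ and $K^j$ be the surgery kernels and cokernels of $f$, with coefficients in $\Z\Gamma$. By \cite[Lemma 2.2]{Wall}, they are direct summands of $H_j(W;\Z\Gamma)$ and $H^j(W;\Z\Gamma)$, and duality gives $K_j\cong K^{2n-j}$. As $W$ has homotopy dimension at most $n$, it follows that $K_j=0$ for $j\ne n$.

By \cite[Lemma 2.3]{Wall}, $K_n$ is finitely generated and stably free. Its rank is $(-1)^n(\chi(W)-\chi(A))$, which is zero by \eqref{eqn:chi}. So $K_n\oplus(\Z\Gamma)^b\cong(\Z\Gamma)^b$ for some $b$. By a theorem of Kaplansky \cite{Kap}, every surjective endomorphism of $(\Z\Gamma)^b$ is injective. Hence $K_n=0$, and $f$ is a homotopy equivalence.
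\end{proof}

\begin{proof}[Proof of \ref{C3} of Theorem~\ref{thm:C}]
The Farrell--Jones conjectures for $\Gamma$ imply the following form of the Borel conjecture; see \cite{BL,DH}. Let a homotopy equivalence between compact aspherical manifolds of dimension at least five, with fundamental group $\Gamma$, restrict to a homeomorphism of the boundaries. Then it is homotopic relative to the boundary to a homeomorphism. We apply this to $f$. By uniqueness of collars, we may take the resulting homeomorphism $W\to A$ to be the identity near $Y$.

This homeomorphism transports the smooth structure of $W$ to a smoothing of $A$ that is standard near $Y$. By \cite{KS}, such a smoothing is classified by an element of $[A/Y,\mathrm{Top}/\mathrm{O}]$. It is diffeomorphic to the standard smoothing if the image of that element in $[A,\mathrm{Top}/\mathrm{O}]$ is trivial.

The quotient map $A\to A/Y=\CP^n/N$ factors through the inclusion $A\to\CP^n$. Since $A$ has homotopy dimension at most $n$, this inclusion is determined up to homotopy by the pullback of the hyperplane class. That pullback is killed by the degree of each component of $D$. If these degrees have greatest common divisor one, then $A\to A/Y$ is null-homotopic, and $W$ is diffeomorphic to $A$.
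\end{proof}

\end{document}
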